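# Finite-volume convex projective manifolds are tame

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-volume properly convex real projective manifold is diffeomorphic to the interior of a compact manifold. We assume neither strict convexity nor finite generation, and the proof covers orbifolds. For indecomposable domains we obtain three further results. The holonomy group determines the domain. In dimension three every end is a generalized cusp. In every dimension the volume has a uniform positive lower bound and bounds the rank of the group linearly.

## 1. Introduction

Let $\Omega\subset\mathbb{RP}^n$, $n\ge2$, be a properly convex open set, and let $\Gamma$ be a discrete group of projective automorphisms of $\Omega$. Volume means the Busemann measure of the Hilbert metric. We call $\Omega$ *decomposable* if the closed cone over it is a direct sum of two nonzero cones.

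A *generalized cusp* is a properly convex manifold diffeomorphic to $L\times[0,\infty)$, with virtually abelian fundamental group, whose boundary $L$ is compact and contains no segment. Ballas, Cooper and Leitner [BCL] classified generalized cusps. Each has a type in $\{0,\dots,n\}$, type $0$ being hyperbolic, and it has finite volume exactly when its type is at most $n-2$. Their classification supplies models for ends. It does not say whether an arbitrary finite-volume manifold has finitely many ends, whether the ends are products, or whether they are generalized cusps.

### Previous results

- Finite-volume quotients were known to have finite topology for surfaces (Marquis [Ma]), for strictly convex $\Omega$ (Cooper–Long–Tillmann [CLT], see also Crampon–Marquis [CM]), and for symmetric $\Omega$ (see [BGS]).
- Fléchelles and Hwang [FH] characterized the Coxeter polytopes whose reflection groups have finite covolume. The resulting ends are hyperbolic.
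- Cooper and Tillmann [CT] showed, for indecomposable $\Omega$, that an end is a generalized cusp if it is assumed to be $\pi_1$-injective with fundamental group virtually $\mathbb Z^{n-1}$.
- For cocompact $\Gamma$ and indecomposable $\Omega$, work of Vey [Ve] and Benoist [Be] shows that $\Gamma$ preserves no other properly convex domain. The finite-covolume case is recorded as open in the introduction of [FH], where it is proved for reflection groups.

To my knowledge, even finite generation of a general finite-covolume group $\Gamma$ was unknown for each $n\ge3$.

### New results

Assume throughout that $\operatorname{vol}(\Omega/\Gamma)<\infty$.

**Theorem A (tameness).** *There is a closed $\Gamma$-invariant subset $\Omega_0\subset\Omega$, a smooth $n$-manifold with boundary, such that $\Omega_0/\Gamma$ is compact and $\Omega\setminus\operatorname{int}\Omega_0$ is equivariantly diffeomorphic to $\partial\Omega_0\times[0,\infty)$. The group $\Gamma$ is finitely presented. If $\Gamma$ is torsion-free, then $\Omega/\Gamma$ is diffeomorphic to the interior of a compact manifold.*

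**Theorem B (the group determines the domain).** *The only nonempty $\Gamma$-invariant convex subset of $\Omega$ is $\Omega$. If $\Omega$ is indecomposable, then $\Gamma$ acts strongly irreducibly on $\mathbb R^{n+1}$, and $\Omega$ is the only properly convex domain it preserves.*

The *holonomy* of an end is the image in $\Gamma$ of the fundamental group of a product neighbourhood of that end.

**Theorem C (ends).** *Let $\Omega$ be indecomposable and $\Gamma$ torsion-free.*

1. *An end of $\Omega/\Gamma$ has a generalized cusp as a neighbourhood if and only if its holonomy is virtually abelian.*
2. *This holds for every end if $n=3$, or if $\Gamma$ is hyperbolic relative to virtually abelian subgroups.*

Combined with [BCL], this shows that every finite-volume convex projective 3-manifold with indecomposable domain is the union of a compact core and finitely many generalized cusps of type 0 or 1.

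**Theorem D (volume bounds).** *There is a constant $c_n$, depending only on $n$, with the following property. If $\Omega$ is indecomposable, then some point of $\Omega$ is moved a distance at most $1$ by at most $c_n$ elements of $\Gamma$. Moreover $\operatorname{vol}(\Omega/\Gamma)\ge1/c_n$, and $\Gamma$ is generated by at most $c_n\operatorname{vol}(\Omega/\Gamma)$ elements.*

Theorem D is the analogue of theorems of Kazhdan–Margulis [KM] and Gelander [Ge] on lattices. Small tori covered by a simplex show that indecomposability is needed there.

Theorem C(2) needs some restriction in high dimension. A torsion-free finite-index subgroup of $\mathrm{SL}_3(\mathbb Z)$, acting on positive definite forms, gives a 5-manifold whose end is not a generalized cusp. I do not know whether this can happen for $n=4$.

### Method

Following Gromov [BGS] and Gelander [Ge], we build a proper function from the displacements of short elements and study its critical points by induction over singular sets. Their arguments use convexity and analyticity of displacement functions, and both fail in Hilbert geometry. Two new ingredients replace them.

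The first is a volume argument showing that the singular sets are complete linear sections of $\Omega$ (§3). The second is a flow $\dot v=\sum\rho_\gamma\,\gamma v$ on the cone over $\Omega$, summed over short elements that commute with all other short elements (§4). It moves each point by a cone-preserving linear map that commutes with the short elements, so it never increases their displacement.

## 2. Preliminaries

### Cones and volume

Let $V=\mathbb R^{n+1}$, and let $C\subset V$ be an open convex cone over $\Omega$. We represent automorphisms by matrices with determinant $\pm1$ that preserve $C$. Write $u\le w$ if $w-u\in\overline C$. A linear map is *positive* if it maps $\overline C$ into itself. Thus $\Omega$ is decomposable exactly when $P$ and $1-P$ are both positive for some projection $P\ne0,1$.

For $v\in C$ put $\|u\|_v=\inf\{t>0:-tv\le u\le tv\}$. The associated operator norm depends only on $x=[v]$, and we write it $\|\cdot\|_x$. If $T$ is positive, then $\|T\|_x=\|Tv\|_v$. For $y=[w]$, the Hilbert metric satisfies
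$$d(x,y)=\tfrac12\log(\|v\|_w\|w\|_v),\qquad \|T\|_y\le e^{2d(x,y)}\|T\|_x. \tag{1}$$

For an automorphism $\gamma$, put $d_\gamma(x)=d(x,\gamma x)$. Then
$$d_\gamma(x)=\tfrac12\log(\|\gamma\|_x\|\gamma^{-1}\|_x),\qquad 1\le\|\gamma^{\pm1}\|_x\le e^{2d_\gamma(x)}. \tag{2}$$
For $0<\delta\le\frac12$ we also have
$$\|\gamma v-v\|_v\le\delta\quad\Longrightarrow\quad d_\gamma(x)\le\tfrac12\log\tfrac{1+\delta}{1-\delta}<2\delta. \tag{3}$$

A *section* is a nonempty set $\Omega_W=\Omega\cap\mathbb P(W)$, where $W\subset V$ is a subspace. We use three standard facts.

**(H1)** The metric $d$ is proper and geodesic, and $\Gamma$ acts properly. The restriction of $d$ to a section is the Hilbert metric of that section. A linear map $T$ with $TC\subset C$ is 1-Lipschitz on $\Omega$.

**(H2)** The volume of an $r$-ball in a $k$-dimensional properly convex domain lies between two positive constants depending only on $k$ and $r$. This follows from Benzécri's compactness theorem [Bz].

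**(H3)** If $\Omega'\subset\Omega$ are properly convex domains, the Busemann density of $\Omega'$ is at least that of $\Omega$. Equality at one point forces $\Omega'=\Omega$.

To see (H3), note that in a bounded affine chart the Finsler norm of a unit vector is $\frac12(1/a+1/b)$, where $a,b$ are the distances to the boundary in its two directions. So the unit balls are nested. If their volumes agree then the norms agree, and hence so do all these distances.

For a subgroup $Z\le\Gamma$, a *cutoff* is a Borel function $\beta\ge0$ with $\sum_{g\in Z}\beta(gx)=1$. The *covolume* of a $Z$-invariant measure $\mu$ is $\int\beta\,d\mu$. It is independent of $\beta$, as one sees by inserting a second cutoff and changing variables. It vanishes only if $\mu=0$. The cutoff need only be defined on an invariant set carrying $\mu$.

**Lemma 2.1.** *Let $C'$ be an open properly convex cone in a vector space $L$. Let $\mathcal B\subset\operatorname{End}L$ be a commutative unital algebra such that $\exp\mathcal B$ preserves $C'$. Then $\mathcal B$ is a product of copies of $\mathbb R$, and its idempotents preserve $\overline{C'}$.*

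*Proof.* If $m\in\mathcal B$ and $m^2=0$, then $v+tmv\in C'$ for all $v\in C'$ and $t\in\mathbb R$, so $m=0$. Hence $\mathcal B$ is a product of copies of $\mathbb R$ and $\mathbb C$. An idempotent $e=\lim_{t\to\infty}\exp(-t(1-e))$ preserves $\overline{C'}$. If $e$ were the unit of a factor $\mathbb C$, then $-e=e\exp(\pi ie)$ would also preserve $\overline{C'}$, forcing $e=0$. ∎

We will combine this with the following observation, obtained by taking Taylor coefficients. A linear space containing $1$ and $\log(1+sX)$ for all small $s\ge0$ contains the algebra $\mathbb R[X]$.

### Short elements

By the Zassenhaus–Kazhdan–Margulis theorem [Ra, Theorem 8.16], there is $\eta_0=\eta_0(n)>0$ with the following property. For any norm on $V$, the elements $g$ of a discrete subgroup of $\mathrm{GL}(V)$ with $\|g-1\|\le\eta_0$ lie in a connected nilpotent Lie subgroup. The constant is uniform in the norm by John's ellipsoid theorem.

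A connected nilpotent linear group splits $V\otimes\mathbb C$ into generalized weight spaces. So its commutators are unipotent, and the semisimple parts of its elements are simultaneously diagonalizable.

Put $\eta=\min(e^{-2}\eta_0,1/24)$. Fix $\varepsilon=\varepsilon(n)\in(0,1/10)$ so that, for any norm on $V$, we have $\|g-1\|\le\eta$ whenever $\|g^{\pm1}\|\le e^{2\varepsilon}$ and all eigenvalues of $g$ have argument in $[-\varepsilon,\varepsilon]$. Such an $\varepsilon$ exists by John's theorem and compactness, because an isometry of a norm with positive eigenvalues is the identity.

Let $\mathcal E$ be the conjugation-invariant set of $\gamma\in\Gamma\setminus\{1\}$ whose eigenvalues all have argument in $[-\varepsilon,\varepsilon]$. Define the finite sets
$$S(x)=\{\gamma\in\mathcal E:d_\gamma(x)<\varepsilon\},\qquad \overline S(x)=\{\gamma\in\mathcal E:d_\gamma(x)\le\varepsilon\}.$$
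For $y$ near $x$ we have $S(x)\subset S(y)\subset\overline S(y)\subset\overline S(x)$. By (2),
$$\|\gamma-1\|_x\le\eta\qquad(\gamma\in\overline S(x)). \tag{4}$$
In particular, $\overline S(x)$ generates a nilpotent group.

**Lemma 2.2.** *If the elements of $\overline S(x)$ do not all commute, then $S(x)$ contains a unipotent element that commutes with all of $\overline S(x)$.*

*Proof.* Let $x=[v]$ and $g,h\in\overline S(x)$, and suppose $c=g^{-1}h^{-1}gh\ne1$. Then $c$ is unipotent, so $c\in\mathcal E$. By (2), both $\|(g-1)v\|_v$ and $\|(h-1)v\|_v$ are at most $3\varepsilon$. The identity
$$c-1=g^{-1}h^{-1}\big((g-1)(h-1)-(h-1)(g-1)\big)$$
and (4) give $\|cv-v\|_v\le6e^{4\varepsilon}\eta\varepsilon\le\varepsilon/2$. So $c\in S(x)$ by (3).

If $c$ fails to commute with some element of $\overline S(x)$, replace it by their commutator. By nilpotence this process stops. ∎

## 3. Flat sets are sections

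Call $\gamma\in\Gamma$ *flat at* $x=[v]$ if $v$ is a sum of eigenvectors of $\gamma$ lying in $\overline C$. Let $Y_\gamma$ be the set of such points.

At a point $x\in Y_\gamma$, the norms $\|\gamma^{\pm1}\|_x$ equal the spectral radii of $\gamma^{\pm1}$. So $d_\gamma$ takes a constant value $\ell(\gamma)$ on $Y_\gamma$. A unipotent $\gamma\ne1$ is nowhere flat, since it would fix $v$ and have bounded powers. Put
$$\mathcal F=\{\gamma\in\mathcal E:Y_\gamma\ne\emptyset,\ \ell(\gamma)<\varepsilon\}.$$
If $\gamma\in\mathcal F$, then $\gamma\in S(y)$ for every $y\in Y_\gamma$.

**Proposition 3.1.** *For $\gamma\in\mathcal F$, the set $Y_\gamma$ is a section. If $Y_\gamma=\Omega$, then $\Omega$ is decomposable.*

*Proof.* Let $s$ be the semisimple part of $\gamma$. Let $\lambda_1>\dots>\lambda_k$ be those positive eigenvalues for which
$$K_i=\overline C\cap\ker(s-\lambda_i)$$
is nonzero. Put $W_i=\operatorname{span}K_i$ and $W=\bigoplus W_i$, with projections $P_i:W\to W_i$. Let $K_i^\circ$ be the interior of $K_i$ in $W_i$.

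We have $Y_\gamma\subset\Omega_W$. In particular $W$ meets $C$, so the open subset $\sum K_i^\circ$ of $W$ lies in $C$. The centralizer $Z$ of $s$ in $\Gamma$ preserves each $K_i$ and commutes with each $P_i$. It contains $\gamma$, and $\gamma/\lambda_i$ is unipotent on $W_i$.

*Step 1: an open set invariant under rescaling the summands.* Choose $\kappa>0$ with $\ell(\gamma)+\kappa<\varepsilon$. Let $O_0$ consist of the points $[\sum w_i]$ such that, for each $i$, the three vectors
$$w_i,\qquad e^\kappa\lambda_iw_i-\gamma w_i,\qquad \gamma w_i-e^{-\kappa}\lambda_iw_i$$
lie in $K_i^\circ$. This set is open in $\Omega_W$. It is nonempty, because for $u_i\in K_i^\circ$ we may take
$$w_i=\sum_{m\in\mathbb Z}e^{-\kappa|m|/2}(\gamma/\lambda_i)^mu_i.$$
On $O_0$ we have $d_\gamma\le\frac12\log(\lambda_1/\lambda_k)+\kappa<\varepsilon$.

The set $O=Z\cdot O_0$ is invariant under $Z$ and under positive rescaling of each summand $W_i$. Let $\nu$ be the Busemann measure of $\Omega_W$ restricted to $O$. If $\Omega_W$ is a point, use counting measure.

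*Step 2: $\nu$ has finite $Z$-covolume.* Let $U$ be the open 1-neighbourhood of $O$ in $\Omega$. Suppose $x\in gU$ with $g\in\Gamma$. Then some conjugate $\gamma'$ of $\gamma$, with semisimple part $gsg^{-1}$, lies in $S(y)$ for a point $y$ with $d(x,y)<1$. By (1) and (4), $\|\gamma'-1\|_x\le\eta_0$.

For fixed $x$, the matrices $gsg^{-1}$ arising in this way are therefore simultaneously diagonalizable. They have the same characteristic polynomial, so there are at most $(n+1)!$ of them. Hence $x\in gU$ for at most $(n+1)!$ cosets $gZ$, and
$$\operatorname{vol}(U/Z)\le(n+1)!\operatorname{vol}(\Omega/\Gamma)<\infty.$$

Let $\beta$ be a cutoff for $Z$. Compute the covolume of $\operatorname{vol}\times\nu$ on $\{(x,y):d(x,y)<1\}$ using first $\beta(y)$ and then $\beta(x)$. This gives
$$\int_O\beta(y)\operatorname{vol}(B(y,1))\,d\nu(y)=\int_U\beta(x)\,\nu(B(x,1))\,d\operatorname{vol}(x).$$
By (H1) and (H2), $\operatorname{vol}(B(y,1))$ is bounded below and $\nu(B(x,1))$ is bounded above. So $\int\beta\,d\nu<\infty$.

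*Step 3: splitting.* In this step, "positive" refers to the cone $\overline C\cap W$. Put $Q_i=P_i+\dots+P_k$. Then $Q_1=1$ is positive. Assume inductively that $Q_i$ is positive.

Fix $[v]\in Y_\gamma$. The operators $T_m=\lambda_i^{-m}\gamma^mQ_i$, $m\ge0$, are positive and satisfy $T_mv\le v$, so they are bounded. Hence the unipotent map $\gamma/\lambda_i$ on $W_i$ is the identity. It follows that $T_m\to P_i$, so $P_i$ is positive.

For $t>0$ put $a=1+tP_i$. Then $a\Omega_W\subset\Omega_W$ and $aO=O$. The measure $a_*\nu$ is the Busemann measure of $a\Omega_W$ restricted to $O$, so $a_*\nu\ge\nu$ by (H3). Since $a$ commutes with $Z$, the function $\beta\circ a$ is another cutoff on $O$. Thus $a_*\nu$ and $\nu$ have the same finite covolume, and so they are equal. By (H3), $a\Omega_W=\Omega_W$.

Therefore $a^{-1}=1-\frac t{1+t}P_i$ is positive. Letting $t\to\infty$ shows that $1-P_i$ is positive. So is $Q_{i+1}=(1-P_i)Q_i$, which completes the induction.

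We conclude that $\overline C\cap W=\bigoplus K_i$ and that $\gamma=\lambda_i$ on $W_i$. Hence $Y_\gamma=\Omega_W$. If $W=V$, then $k\ge2$ because $\gamma\ne1$, so $\Omega$ is decomposable. ∎

## 4. A proper function and a flow

### The function

Let $\mathcal P$ be the space of real polynomials of degree at most $n+1$, with a fixed nondegenerate Gaussian probability measure. For $\gamma\in\mathcal E$ and $x=[v]$ put
$$\Pi_\gamma(x)=\{p\in\mathcal P:p(\gamma)v\in\overline C\}.$$
This is a closed convex cone. Since $v\in C$, its interior is the nonempty set $\{p:p(\gamma)v\in C\}$. Let $\tau_\gamma(x)$ be its measure. The boundary of the cone is a null set, so $\tau_\gamma$ is continuous by dominated convergence.

This cone detects flatness. Let $\mu_1,\dots,\mu_r$ be the distinct positive eigenvalues of $\gamma$. Let $m(T)=\prod(T-\mu_i)$, and let $e_1,\dots,e_r$ be the Lagrange interpolation polynomials at the $\mu_i$. Then
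$$x\in Y_\gamma\iff \pm m,e_1,\dots,e_r\in\Pi_\gamma(x). \tag{5}$$

Define
$$f_\gamma=(1+\tau_\gamma)\max(\varepsilon-d_\gamma,0),\qquad F=\sum_{\gamma\in\mathcal E}f_\gamma.$$
We have $0\le f_\gamma\le1$, and $f_\gamma(x)>0$ exactly when $\gamma\in S(x)$. The sum is locally finite, so $F$ is continuous. It is also $\Gamma$-invariant.

Put $N_R(x)=\#\{g\in\Gamma:d_g(x)\le R\}$.

**Lemma 4.1.** *We have $N_R(x)\le c(n,R)(1+F(x))$. The set $\{F\le b\}$ contains at most $c(n)(1+b)\operatorname{vol}(\Omega/\Gamma)$ orbits that are pairwise at distance at least $1$. In particular, $F$ is proper on $\Omega/\Gamma$.*

*Proof.* The elements counted by $N_R(x)$ satisfy $\|g^{\pm1}\|_x\le e^{2R}$. Partition them into sets of $\|\cdot\|_x$-diameter at most $e^{-2R}\varepsilon/4$. The number of sets needed is bounded in terms of $n$ and $R$.

Distinct $g,h$ in one set satisfy $\|g^{-1}h-1\|_x\le\varepsilon/4$. So $g^{-1}h\in\mathcal E$, and by (3) it contributes at least $\varepsilon/2$ to $F(x)$. Each set therefore has at most $1+2F(x)/\varepsilon$ elements. This proves the first claim.

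The image of $B(x,\frac12)$ in $\Omega/\Gamma$ has volume at least $\operatorname{vol}(B(x,\frac12))/N_1(x)$. With (H2), this gives the second claim. Thus $\{F\le b\}/\Gamma$ is closed and bounded, hence compact. ∎

### The flow

For $\gamma\in\mathcal E$, consider the open set
$$U_\gamma=\{x:\gamma\in S(x)\text{ and }\gamma\text{ commutes with }\overline S(x)\}.$$
Choose smooth functions $\rho_\gamma\ge0$ with
$$\{\rho_\gamma>0\}=U_\gamma,\qquad \rho_{g\gamma g^{-1}}(gx)=\rho_\gamma(x),\qquad \sum_\gamma\rho_\gamma\le1.$$
The first two conditions can be met because every open subset of the orbifold $(\mathcal E\times\Omega)/\Gamma$ is the positivity set of a smooth nonnegative function. For the third, divide by $1+\sum\rho_\gamma$.

The vector field
$$v\longmapsto\sum_\gamma\rho_\gamma([v])\,\gamma v$$
on $C$ descends to a smooth $\Gamma$-invariant field on $\Omega$. By (2) it has bounded Hilbert norm, so it is complete. We write $x_t$, $t\in\mathbb R$, for its flow.

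Call $x$ *critical* if every element of $S(x)$ is flat at $x$. This includes the case $S(x)=\emptyset$.

**Lemma 4.2.**

1. *For $x\in\Omega$ and $t\ge0$ we have $x_t=\Phi_tx$, where $\Phi_t$ depends on $x$, lies in the closed convex cone spanned by $\Gamma$, and satisfies $\Phi_tC\subset C$.*
2. *If $\gamma\in S(x)$ and $t\ge0$, then $d_\gamma(x_t)\le d_\gamma(x)$ and $\Pi_\gamma(x)\subset\Pi_\gamma(x_t)$. Hence every $f_\gamma$ is nondecreasing along every flow line.*
3. *For $\gamma\in\mathcal F$, the section $Y_\gamma$ is invariant under the flow.*
4. *If $x$ is not critical, then $F(x_t)>F(x)$ for all $t>0$.*

*Proof.* (1) Put $\Xi(t)=\sum\rho_g(x_t)g$. The lifted flow line solves $\dot v=\Xi(t)v$, whose fundamental solution is
$$\Phi_t=1+\int_0^t\Xi(s)\,ds+\int_0^t\!\int_0^{s}\Xi(s)\Xi(s')\,ds'\,ds+\cdots. \tag{6}$$
Every term lies in the closed convex cone spanned by $\Gamma$, and the first term is the identity.

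(2) As long as $\gamma\in S(x_t)$, it commutes with $\Xi(t)$, and hence with $\Phi_t$. Then (H1) gives
$$d_\gamma(x_t)=d(\Phi_tx,\Phi_t\gamma x)\le d_\gamma(x)<\varepsilon.$$
So $\gamma$ stays in $S(x_t)$ for all $t\ge0$. The inclusion of cones follows from $p(\gamma)\Phi_tv=\Phi_tp(\gamma)v$.

(3) If $y\in Y_\gamma$ and $\rho_g(y)>0$, then $g$ commutes with $\gamma$, so $g$ preserves the linear span of $Y_\gamma$. The vector field is therefore tangent to $Y_\gamma$, which is a closed submanifold of $\Omega$ by Proposition 3.1.

(4) There is a $\gamma$ with $\rho_\gamma(x)>0$ that is not flat at $x=[v]$. If $\overline S(x)$ is commutative, this is the hypothesis. Otherwise Lemma 2.2 provides one.

Fix $t>0$. By part (2), it suffices to show that $\tau_\gamma(x_t)\ne\tau_\gamma(x)$. Suppose they are equal. Then the nested convex cones $\Pi_\gamma(x)$ and $\Pi_\gamma(x_t)$ coincide. Put $L=\mathbb R[\gamma]v$. Comparing the interiors of the two cones gives
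$$w\in C\iff\Phi_tw\in C\qquad(w\in L).$$

By (6), $\Phi_t=1+c\gamma+R$ with $c>0$ and $R$ positive. Let $0\le s\le c$ and $w\in L\cap\partial C$. Then $0\le(1+s\gamma)w\le\Phi_tw$ and $\Phi_tw\notin C$, so $(1+s\gamma)w\in\partial C$.

Thus, for small $s\ge0$, the invertible map $1+s\gamma$ sends $C\cap L$ into itself and sends its boundary into its boundary. The image of $C\cap L$ is then open and closed in $C\cap L$, so $1+s\gamma$ is a linear automorphism of this cone.

The Lie algebra of the linear automorphism group of $C\cap L$ therefore contains $1$ and $\log(1+s\gamma|_L)$, and so contains $\mathbb R[\gamma|_L]$. By Lemma 2.1, the minimal idempotents of this algebra split $v$ into eigenvectors of $\gamma$ in $\overline C$. So $\gamma$ is flat at $x$, a contradiction. ∎

**Lemma 4.3.**

1. *If $F(x_t)$ has a finite limit $b$ as $t\to+\infty$ or as $t\to-\infty$, then $b$ is the value of $F$ at a critical point.*
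2. *If $\gamma\in\mathcal E$ and $x\notin Y_\gamma$, then $f_\gamma(x_t)\to0$ as $t\to-\infty$.*

*Proof.* (1) By properness, there are times $t_j$ tending to the given end of $\mathbb R$ and elements $g_j\in\Gamma$ with $g_jx_{t_j}\to z$. For every $t$ we have $F(z_t)=\lim F(x_{t_j+t})=b$. So $z$ is critical by Lemma 4.2(4).

(2) The limit exists by monotonicity. Suppose it is positive, and take $t_j\to-\infty$, $g_j$ and $z$ as in part (1). The elements $g_j\gamma g_j^{-1}$ move $z$ a bounded distance. After passing to a subsequence, they all equal one element $\gamma'$. Then $f_{\gamma'}(z)>0$, so $\gamma'$ is flat at the critical point $z$.

For large $j$, any given interior point of $\Pi_{\gamma'}(z)$ lies in
$$\Pi_{\gamma'}(g_jx_{t_j})=\Pi_\gamma(x_{t_j})\subset\Pi_\gamma(x).$$
Hence $\Pi_{\gamma'}(z)\subset\Pi_\gamma(x)$. Since $\gamma$ and $\gamma'$ have the same eigenvalues, (5) gives $x\in Y_\gamma$, a contradiction. ∎

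## 5. Proof of Theorem A

A *stratum* is a nonempty intersection of sets $Y_\gamma$ with $\gamma\in\mathcal F$. We include $\Omega$ as the empty intersection. Strata are flow-invariant sections. For a stratum $Y$ put
$$\Sigma(Y)=\{\gamma\in\mathcal F:Y\subset Y_\gamma\}.$$
This set determines $Y$. It lies in $S(y)$ for every $y\in Y$, so it is finite.

**Proposition 5.1.** *The function $F$ is bounded on the set of critical points.*

*Proof.* We construct numbers $m_0\le m_1\le\cdots$ with the following property:

> Every critical point $x$ lies in a stratum $Y$ such that $|\Sigma(Y)|\le m_k$, and either $\Sigma(Y)=S(x)$ or $\operatorname{codim}Y\ge k$.

For $k=n+1$ this gives $F(x)\le|S(x)|\le m_{n+1}$, as required. For $k=0$, take $Y=\Omega$ and $m_0=|\Sigma(\Omega)|$.

Suppose $m_k$ has been found, and let $x$ and $Y$ be as in the property. If $\Delta=S(x)\setminus\Sigma(Y)$ is empty, keep $Y$. Otherwise, since $x$ is critical, $\Delta\subset\mathcal F$. For each $\gamma\in\Delta$, the set $Y\cap Y_\gamma$ is a section of smaller dimension than $Y$ that contains $x$.

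Choose $y\in Y$ outside these finitely many sections, and so close to $x$ that
$$\Delta\subset S(y),\qquad \sum_{\gamma\notin S(x)}f_\gamma(y)\le1.$$
The function $t\mapsto\sum_{\gamma\in\Delta}f_\gamma(y_t)$ is continuous and positive at $0$. By Lemma 4.3(2), it tends to $0$ as $t\to-\infty$. Choose $t\le0$ at which its value lies in $(0,1]$, and put $z=y_t\in Y$. By monotonicity,
$$F(z)\le m_k+2.$$
Moreover, $\Sigma(Y)\cup\{\gamma\}\subset S(z)$ for some $\gamma\in\Delta$.

The group $\Gamma$ acts cocompactly on $\{F\le m_k+2\}$. So the subsets of $S(z)$, as $z$ ranges over this set, fall into finitely many conjugacy classes. Hence $Y'=Y\cap Y_\gamma$ belongs to a finite list of $\Gamma$-orbits of strata, and this list does not depend on $x$.

The stratum $Y'$ contains $x$ and has codimension at least $k+1$. Take $m_{k+1}\ge m_k$ to be an upper bound for $|\Sigma(Y')|$ on the list. ∎

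*Proof of Theorem A.* Let $b$ bound $F$ on the critical points. Let $U$ be the open union of the flow lines that meet $\{F>b\}$. By Lemma 4.3(1), every $x\in U$ satisfies
$$\lim_{t\to+\infty}F(x_t)=\infty,\qquad\lim_{t\to-\infty}F(x_t)\le b.$$

Choose a smooth invariant function $\theta:\Omega\to[0,1]$ equal to $0$ on $\{F\le b+1\}$ and to $1$ on $\{F\ge b+2\}$. On $U$ define
$$\sigma(x)=\int_{-\infty}^0\theta(x_t)\,dt-\int_0^\infty\big(1-\theta(x_t)\big)\,dt.$$
By monotonicity of $F$, both integrands vanish for large $|t|$, locally uniformly in $x$. So $\sigma$ is smooth and invariant. It satisfies $\sigma(x_t)=\sigma(x)+t$, so the flow gives an equivariant diffeomorphism $\sigma^{-1}(0)\times\mathbb R\to U$.

We have $\sigma<0$ where $F<b+1$, and $\sigma>0$ where $F>b+2$. Thus $\{\sigma\ge0\}$ is closed in $\Omega$, and
$$\Omega_0=\Omega\setminus\{\sigma>0\}$$
is a closed subset of $\{F\le b+2\}$. It has all the required properties.

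The set $\Omega_0$ is a deformation retract of $\Omega$, so it is contractible. Since $\Gamma$ acts on it properly and cocompactly, $\Gamma$ is finitely presented. If $\Gamma$ is torsion-free, then $\Omega/\Gamma$ is obtained from the compact manifold $\Omega_0/\Gamma$ by attaching an open collar. ∎

## 6. Proof of Theorem B

**Invariant convex subsets.** Let $\Omega'\subset\Omega$ be nonempty, convex and invariant, and let $C'\subset\overline C$ be the closure of the cone over it. The maps $\Phi_t$ of Lemma 4.2(1) preserve $C'$ and are 1-Lipschitz. So $d(x_t,\Omega')\le d(x,\Omega')$ for $t\ge0$.

Every point of $\Omega$ has the form $x_t$ with $x\in\Omega_0$ and $t\ge0$. As $\Omega_0/\Gamma$ is compact, there is an $R$ with $d(\cdot,\Omega')<R$ on all of $\Omega$.

We finish as Vey does in the cocompact case. Let $q$ span an extreme ray of $\overline C$, and choose $v_j\in C$ with $v_j\to q$. There are $w_j\in C'$ with $v_j\le w_j\le e^{2R}v_j$. A subsequential limit $w\in C'$ satisfies $q\le w\le e^{2R}q$, so it is a positive multiple of $q$. Hence $C'=\overline C$, and $\Omega'=\Omega$ by convexity.

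**Irreducibility.** We use the Cheng–Yau affine sphere; see [Lo]. It gives a smooth equivariant lift $\phi:\Omega\to C$ and a complete invariant Riemannian metric $h$, with Levi-Civita connection $\nabla$, such that the flat connection $D$ of $V$ satisfies
$$D_X\phi_*Y=\phi_*(\nabla_XY+A_XY)+h(X,Y)\phi.$$
The cubic form $h(A_XY,Z)$ is symmetric and trace-free, and its covariant derivative is totally symmetric. It is bounded by a theorem of Calabi [Ca]. The metric $h$ is bi-Lipschitz to the Hilbert metric by Benoist–Hulin [BH]. The integration argument below is the standard one for harmonic metrics on flat bundles; compare [Co].

Identify $\Omega\times V$ with $T\Omega\oplus\mathbb R\phi$, and give it the metric $h\oplus1$. Then $D=\widehat\nabla+\Psi$, where $\widehat\nabla=\nabla\oplus d$ is a metric connection and
$$\Psi_X(Y,u)=(A_XY+uX,\ h(X,Y))$$
is self-adjoint. The properties of $A$ show that $\Psi$ is bounded and that $\sum_i(\widehat\nabla_{e_i}\Psi)_{e_i}=0$ for an orthonormal frame $(e_i)$.

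Suppose a finite-index subgroup $\Gamma'$ preserves a subspace $0\ne W\ne V$. By Theorem A and Selberg's lemma, we may take $\Gamma'$ torsion-free. Let $P_x$ be the orthogonal projection onto $W$ at $x$, and put $B_X=(1-P)\Psi_XP$. Since $W$ is $D$-parallel, $\widehat\nabla_XP=-(B_X+B_X^*)$. So the bounded $\Gamma'$-invariant 1-form $\omega(X)=\operatorname{tr}(P\Psi_X)$ satisfies
$$\operatorname{div}\omega=-2\sum_i|B_{e_i}|^2.$$

On $\Omega/\Gamma'$, integrate this against a compactly supported, nonnegative, 1-Lipschitz function equal to $1$ on a ball of radius $r$. The integral is bounded in absolute value by $\sup|\omega|$ times the volume outside that ball. This tends to $0$ as $r\to\infty$, so $B=0$.

It follows that $\widehat\nabla P=0$ and $[\Psi,P]=0$. Hence $P$ is a constant endomorphism of $V$. The vector field it induces on $\Omega$ has $h$-norm at most $|P\phi|\le1$, so it is complete. Thus $e^{tP}C=C$ for all $t$. Rescaling and letting $t\to\pm\infty$ shows that $P$ and $1-P$ are positive. So $\Omega$ is decomposable.

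**Uniqueness.** Let $\Omega$ be indecomposable, so that $\Gamma$ is strongly irreducible. Such a group has a smallest invariant properly convex domain [Be, Proposition 3.1]. By the first part, that domain is $\Omega$. So any invariant properly convex domain $\Omega'$ contains $\Omega$, and the duals satisfy $\Omega'^*\subset\Omega^*$.

The conormal map is an equivariant isometry between the affine-sphere metrics of $\Omega$ and $\Omega^*$ [Lo]. So the dual action also has finite covolume. Applying the first part to it gives $\Omega'^*=\Omega^*$, and hence $\Omega'=\Omega$. ∎

## 7. Proof of Theorem C

Let $\widetilde E$ be a component of $\{\sigma\ge0\}$, and let $H$ be its stabilizer. Then $E=\widetilde E/H\cong L\times[0,\infty)$, with $L$ a closed manifold, is a neighbourhood of an end with holonomy $H$. The group $H$ is finitely generated.

### Part (1)

The condition is clearly necessary. Conversely, suppose $A\cong\mathbb Z^r$ is a normal subgroup of finite index in $H$. Put $N=\Omega/A$ and $E_A=\widetilde E/A$.

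The closed subset $E_A\subset N$ is a finite cover of $E$. So it has finite volume, compact boundary and one end. By (H2), it cannot contain infinitely many disjoint embedded balls of a fixed radius. Therefore
$$\min_{a\in A\setminus\{1\}}d_a(x)\longrightarrow0\quad\text{as $x$ goes to infinity in }E_A. \tag{7}$$
Steps 5 and 6 below follow the strategy of [CT].

*Step 1: $r=n-1$.* The abelian group $A$ is not irreducible on $V$, so $N$ has infinite volume by Theorem B. Hence $\partial E_A$ separates $N$ into two noncompact pieces, and so represents a nonzero class in $H_{n-1}(N;\mathbb Z/2)$. Also $H_n(N;\mathbb Z/2)=0$. Since $N$ is a $K(\mathbb Z^r,1)$, we get $r=n-1$.

*Step 2: no proper $A$-invariant subspace $W$ meets $C$.* Otherwise $\Omega_W/A$ is a $K(\mathbb Z^{n-1},1)$ manifold of dimension at most $n-1$, so it is compact. Given $\delta>0$, (7) and (2) provide $a\in A\setminus\{1\}$ such that $a^{\pm1}$ have spectral radius less than $e^\delta$. For $w\in C\cap W$, the vector
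$$w'=\sum_{m\in\mathbb Z}e^{-\delta|m|}a^mw\in C\cap W$$
satisfies $d_a([w'])\le\delta$. As $\delta$ is arbitrary, this contradicts compactness.

*Step 3: $\Omega$ lies in an abelian Lie group.* Let $\mathcal B$ be the commutative algebra spanned by $A$, and fix $v_0\in C$. The map $b\mapsto bv_0$ is onto $V$ by Step 2, and it is then injective by commutativity. Use it to identify $V$ with $\mathcal B$, so that $A\subset C$. By Step 2 again, every element of $C$ is a unit.

Let $\chi:\mathcal B\to\mathbb C$ be a unital $\mathbb R$-algebra homomorphism. The convex set $\chi(C)$ contains the group $\chi(A)$ and omits $0$. This forces $\chi(A)\subset\mathbb R_{>0}$. So $\chi$ is real-valued and positive on $C$.

Thus $\mathcal B$ is a product of local algebras with residue field $\mathbb R$. The exponential is an isomorphism from $(\mathcal B,+)$ onto
$$\mathcal B^+=\{b:\chi(b)>0\text{ for all }\chi\}\supset C.$$
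The group $\mathcal G=\mathcal B^+/\mathbb R_{>0}\cong\mathbb R^n$ is a convex open subset of an affine chart $\{\chi=1\}$. It acts affinely on that chart, and it contains $\Omega$. The discrete subgroup $A$ is a lattice in the kernel $G$ of a nonzero continuous homomorphism $u:\mathcal G\to\mathbb R$.

*Step 4: $\widetilde E$ is closed in $\mathcal G$.* Otherwise some points $y_j\in\widetilde E$ converge to $q\in\mathcal G\cap\partial\Omega$. Since $A$ acts properly on $\mathcal G$, their images go to infinity in $E_A$. By (7), there are $a_j\in A\setminus\{1\}$ with $d_{a_j}(y_j)\to0$.

Let $T$ be the sum of a basis of $\mathcal B$ chosen from $A$. A representative of $q$ in $\overline C$ is a unit, so $T$ sends it to a sum of basis vectors lying in $\overline C$. Hence $Tq\in\Omega$. Now $Ty_j\to Tq$, while (H1) gives $d_{a_j}(Ty_j)\le d_{a_j}(y_j)\to0$. This is impossible, because $A$ acts freely and properly on $\Omega$.

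So $E_A$ is a closed, one-ended subset of the cylinder $\mathcal G/A\cong T^{n-1}\times\mathbb R$, with compact frontier. After changing the sign of $u$ if necessary, it agrees outside a compact set with $B_t/A$, where $B_t=\{u\ge t\}$. Fix $t$ large enough that $B_t\subset\widetilde E$.

*Step 5: $B_t$ is convex.* The set
$$K=\bigcap_{g\in G}g(\overline\Omega\cap\mathcal G)$$
is convex, closed in $\mathcal G$ and $G$-invariant, and it contains $B_t$. If $K=\mathcal G$, then $\Omega=\mathcal G$, which is decomposable by Lemma 2.1. So $K=B_{t_0}$ for some $t_0$. The set $B_t$ is a $\mathcal G$-translate of $K$, hence convex.

*Step 6: $\{u=t\}$ contains no segment.* Suppose it does. After a translation, there is a nonscalar $X\in\mathcal B$ with $[1+sX]\in G$ for all small $s\ge0$. The preimage of $G$ in $\mathcal B^+$ is $\exp\mathfrak g$ for a linear subspace $\mathfrak g$ containing $1$. So $\mathbb R[X]\subset\mathfrak g$. Lemma 2.1, applied to the cone over $\operatorname{int}B_t$, gives an idempotent $P\ne0,1$ in $\mathfrak g$.

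Since $G/A$ is compact, there are elements $a_j\in A$ of the form
$$a_j=c_je^{t_jP}g_j,\qquad c_j>0,\quad t_j\to\infty,\quad g_j\to1.$$
Then $c_j^{-1}e^{-t_j}a_j\to P$ and $c_ja_j^{-1}\to1-P$. Both limits are positive, which contradicts indecomposability.

*Step 7: descent to $E$.* The group $H$ normalizes $A$, and hence $\mathcal B^+$ and $G$. It preserves the set $\mathcal G\subset\mathbb P(V)$, which is the $\mathcal B^+$-orbit of any point of $\Omega$, and it permutes the level sets of $u$. The resulting action of the finite group $H/A$ on $\mathbb R$ preserves the end $+\infty$, because $H$ preserves $\widetilde E$. So this action is trivial.

Thus $B_t/H\subset E$ is a neighbourhood of the end. The proper submersion $u$ makes it a product, and its boundary is compact and contains no segment. It is a generalized cusp.

### Part (2)

We use a standard property of a torsion-free group $H'$ that is hyperbolic relative to virtually abelian subgroups (see [Os]). Every nontrivial nilpotent subgroup of $H'$ lies in a unique maximal virtually nilpotent subgroup. The latter is either maximal parabolic or infinite cyclic. It is virtually abelian and equals its own normalizer.

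We claim that if $H$ is contained in such a group $H'$, then $H$ is virtually abelian. For large $t$, every point $x$ of the connected set $\widetilde E\cap\{\sigma\ge t\}$ has $F(x)>0$ and is more than $\varepsilon$ from $\partial\widetilde E$. So $\emptyset\ne S(x)\subset H$.

Let $Q(x)\le H'$ be the maximal virtually nilpotent subgroup containing $S(x)$. Since $S(x)\subset S(y)$ for $y$ near $x$, the subgroup $Q(x)$ is locally constant, hence constant. It is therefore normalized by $H$, and so it contains $H$. This proves the claim.

If $\Gamma$ is hyperbolic relative to virtually abelian subgroups, take $H'=\Gamma$.

Now let $n=3$. To show that $H$ is virtually abelian, we may pass to the orientation cover. Then $H$ is the image of the fundamental group of a boundary component of the compact, orientable, irreducible manifold $\Omega_0/\Gamma$. That component has a compression-body neighbourhood whose inner boundary is incompressible [Bo]. Hence $H$ is a free product of finitely many closed orientable surface groups and infinite cyclic groups. Such a group is hyperbolic relative to its $\mathbb Z^2$ factors, so we may take $H'=H$. ∎

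## 8. Proof of Theorem D

In this section, "bounded" and $O(\cdot)$ refer to constants depending only on $n$. Write $\mathsf v=\operatorname{vol}(\Omega/\Gamma)$.

By Proposition 3.1, the sets $Y_\gamma$, $\gamma\in\mathcal F$, form a locally finite family of proper sections. Their complement $\Omega^\circ$ is open, dense and flow-invariant. Lemmas 4.2(2) and 4.3(2) give
$$F(x_t)\to0\quad\text{as }t\to-\infty,\qquad x\in\Omega^\circ. \tag{8}$$
So the open set $\Theta=\{F<1\}$ is nonempty. Lemma 4.1 now gives the first two assertions of the theorem.

**A graph.** Let $\mathcal N\subset\Theta$ be the preimage of a maximal 1-separated subset of $\Theta/\Gamma$. It consists of $O(\mathsf v)$ orbits, and $N_6$ is bounded on it. Join two points of $\mathcal N$ by an edge if their distance is at most $3$.

A ball of radius $3$ meets boundedly many of these orbits by (H2). It contains boundedly many points of each, by the bound on $N_6$. So the graph has bounded valence, vertex stabilizers of bounded order, and $O(\mathsf v)$ orbits of edges. We will make it connected by adding $O(\mathsf v)$ further orbits of edges.

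**Chambers.** Call the codimension-one sets $Y_\gamma$, $\gamma\in\mathcal F$, *walls*. Call the components of the complement of their union *chambers*. Each chamber $\mathfrak c$ is convex and flow-invariant. The set $\mathfrak c\cap\Omega^\circ$ is path-connected, because only sections of codimension at least two are removed from $\mathfrak c$.

The set $\mathfrak c\cap\Omega^\circ\cap\Theta$ is nonempty by (8). It is also path-connected. Indeed, join two of its points by a path in $\mathfrak c\cap\Omega^\circ$ and flow that path backwards. By (8), monotonicity and compactness, it eventually lies in $\Theta$, and its endpoints never leave $\Theta$.

Let $\mathcal N_{\mathfrak c}$ be the set of vertices at distance less than $1$ from $\mathfrak c\cap\Omega^\circ\cap\Theta$. It follows that $\mathcal N_{\mathfrak c}$ is nonempty and lies in one component of the graph. Every vertex belongs to some $\mathcal N_{\mathfrak c}$.

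**Crossing walls.** A *side* is a pair $(\mathfrak c,Y)$ consisting of a chamber and a wall, such that $\overline{\mathfrak c}\cap Y$ has nonempty interior in $Y$. We claim that there are $O(\mathsf v)$ orbits of sides.

Given a side, write $F=F_1+F_2$, where $F_1=\sum_{\gamma\in\Sigma(Y)}f_\gamma$. Choose a point of $\overline{\mathfrak c}\cap Y$ that lies in no set $Y_\gamma\ne Y$ with $\gamma\in\mathcal F$. Using Lemma 4.3(2), flow it backwards until $F_2<\frac12$. Move it slightly into $\mathfrak c\cap\Omega^\circ$, keeping $F_2<\frac12$ and $F_1>0$. Then flow backwards again until $0<F_1<\frac12$.

We obtain a point $z\in\mathfrak c\cap\Theta$ and an element $\gamma\in S(z)$ with $Y_\gamma=Y$. Choose $p\in\mathcal N$ with $d(p,z)<1$. Then $d_\gamma(p)<3$, so for a given $p$ there are at most $N_3(p)$ possibilities for $Y$. Likewise, the convex ball $B(p,1)$ meets at most $N_3(p)$ walls, and hence at most $2^{N_3(p)}$ chambers. Since $N_3(p)$ is bounded, the claim follows.

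For each orbit of sides $(\mathfrak c,Y)$, add one orbit of edges joining $\mathcal N_{\mathfrak c}$ to $\mathcal N_{\mathfrak c'}$, where $\mathfrak c'$ is the chamber across that side. Any two chambers are related by finitely many such crossings, as one sees along a generic segment. So the enlarged graph is connected.

A group acting on a connected graph is generated by the stabilizers of suitable representatives of the vertex orbits, together with one element for each orbit of edges. Here this gives $O(\mathsf v)$ generators. ∎
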